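\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Markov codings for maps with arbitrary critical sets]
{On Markov codings for smooth maps with arbitrary critical sets and for their random compositions}
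\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Symbolic dynamics, non-invertible maps, critical points, hyperbolic measures, random dynamical systems}
\subjclass[2020]{Primary: 37D25, 37B10; Secondary: 37D35, 37H15}

\begin{abstract}
We prove that the hyperbolic measures of any $C^{1+\beta}$ self-map of a closed manifold are coded, one-to-one, by a single locally compact Markov shift, with no hypothesis on the critical set or on how fast orbits approach it. One alphabet serves for all maps, and multiplying their transition matrices codes random compositions.
\end{abstract}

\maketitle

\section{Introduction}

One of the guiding principles of smooth ergodic theory is that hyperbolic behavior can be described by Markov chains. It is borne out by the Markov partitions of Axiom A diffeomorphisms \cite{Bow75}, by Hofbauer's diagrams for interval maps \cite{Hof79}, by Katok's horseshoes \cite{Kat80} and by the countable Markov partitions of Sarig \cite{Sar13}. The last of these underlie much of what is known about periodic orbits and equilibrium states of surface diffeomorphisms (see for instance \cite{Sar11,BCS22}).

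For non-invertible maps, the available versions of Sarig's theorem ask that the critical set be non-flat and that typical orbits approach it slowly. Here we remove both requirements. Informally (the precise statements are in Section \ref{sec:statements}), we prove the following.

\begin{theorem}\label{theo:intro}
The hyperbolic part of the natural extension of any $C^{1+\beta}$ map of a closed manifold is a countable Markov shift.
\end{theorem}

In particular, the measures that we code may have $-\infty$ as a Lyapunov exponent and may give positive mass to the critical set.

Let us recall the objects involved. The \emph{natural extension} of $f:M\to M$ is the left shift $\widehat f$ on
\[
\widehat M=\{(y_n)_{n\in\Z}:\ f(y_n)=y_{n+1}\text{ for all }n\}.
\]
Each $f$-invariant probability measure $\mu$ has a unique invariant lift $\widehat\mu$, and lifting preserves entropy and ergodicity. The derivative of $f$ defines a \emph{semi-invertible} cocycle over $\widehat f$: the base map is invertible, but the matrices need not be. For such cocycles we have the following theorem of Froyland, Lloyd and Quas \cite{FLQ10}. Let $T$ be an invertible ergodic transformation of a standard probability space and let $B$ be a measurable $d\times d$ matrix function with $\log^+|B|$ integrable. Then there are \emph{Lyapunov exponents} $\gamma_1>\dots>\gamma_l\ge-\infty$ and, almost everywhere, a measurable splitting $\R^d=E^1_z\oplus\dots\oplus E^l_z$ such that
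\begin{itemize}
\item $B(z)E^i_z\subset E^i_{Tz}$, with equality if $\gamma_i>-\infty$;
\item $\frac1n\log|B(T^{n-1}z)\cdots B(z)v|\to\gamma_i$ as $n\to+\infty$ for all $v\in E^i_z\setminus\{0\}$.
\end{itemize}
Given $\chi\ge0$, an ergodic measure is \emph{$\chi$-hyperbolic} if the derivative cocycle has no exponent in $[-\chi,\chi]$, and \emph{hyperbolic} if it is $0$-hyperbolic. The exponents are allowed to have all the same sign.

For $\chi>0$, a finite-to-one coding of the $\chi$-hyperbolic measures was constructed by Sarig \cite{Sar13} for surface diffeomorphisms and by Ben Ovadia \cite{BO18} for diffeomorphisms in any dimension. Buzzi \cite{Buz20} showed how to make such codings injective. Araujo, Lima and Poletti \cite{ALP24} treated non-invertible maps. They assume that the inverse branches and their derivatives are controlled by powers of the distance to the critical set, and they code the \emph{adapted} measures, those for which the logarithm of this distance is integrable. The same hypotheses appear in \cite{LOP}. The recent work \cite{XZZ}, which follows \cite{BO} in allowing $\chi=0$, also assumes these bounds on the inverse branches and uses charts that shrink near the critical set.

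From \cite{Sar13} we take the general plan of shadowing chains of charts and proving that the size of the charts is essentially determined by the shadowing orbit, as well as the use of separate scale parameters for the future and the past. Our norms are a version of the Lyapunov norms for semi-invertible cocycles of Backes \cite{Bac17}, who handles the exponent $-\infty$ by summing over the future only; see also \cite{LW} for Lyapunov charts of degenerate maps. We compare nearby products of matrices by means of cones, as in \cite{Kal11,Bac17}. What lets us dispense with inverse branches is that our symbols are approximate solutions of four one-step identities, none of which involves the inverse of the derivative. The comparison of sizes then reduces to a telescoping sum. Injectivity comes from a subset construction applied to a Bowen relation in the sense of \cite{BB17}; related constructions are found in \cite{Fri87,Buz20}.

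Since each of these identities involves a single application of the map, the same proof codes arbitrary sequences of maps. For random systems this extends the uniformly hyperbolic codings of \cite{GK99} to the non-uniform setting, and the transition matrix at time $n$ depends only on the map applied at time $n$.

\section{Statements}\label{sec:statements}

Let $M$ be a closed connected Riemannian manifold and $\beta\in(0,1]$. Let $\cE$ be the set of all $C^{1+\beta}$ maps $M\to M$, with the Borel structure of the $C^1$ topology. On $\widehat M$ we use the distance $\sup_{n\le0}2^n\dist(y_n,z_n)$.

Given a countable set $\cA$, we endow $\cA^\Z$ with the left shift $\sigma$ and the distance $\exp(-\min\{|n|:a_n\ne b_n\})$. The \emph{Markov shift} of a directed graph on $\cA$ is the set $\Sigma\subset\cA^\Z$ of its bi-infinite paths. The graph is \emph{locally finite} if every vertex has finitely many incoming and outgoing edges; then $\Sigma$ is locally compact. For any set of sequences $\Sigma$, we write $\Sigma^\#$ for those in which some letter occurs infinitely often in the future and some letter occurs infinitely often in the past. By Poincar\'e recurrence, $\Sigma^\#$ carries every invariant probability measure on $\Sigma$.

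\subsection{Main results}

\begin{theorem}\label{theo:main}
Let $f\in\cE$ and $\chi\ge0$. There are a Markov shift $\Sigma$, defined by a countable locally finite graph, and a map $\pi:\Sigma\to\widehat M$ with $\pi\circ\sigma=\widehat f\circ\pi$ such that

i) $\pi$ is uniformly continuous, and it is H\"older continuous if $\chi>0$;

ii) $\pi$ is injective on $\Sigma^\#$;

iii) an ergodic $f$-invariant probability measure $\mu$ satisfies $\widehat\mu(\pi(\Sigma^\#))=1$ if and only if it is $\chi$-hyperbolic.
\end{theorem}

By the Lusin--Souslin theorem, $\pi(\Sigma^\#)$ is a Borel set on which $\pi$ has a Borel inverse. Thus $\pi$ gives a bijection between the ergodic measures of $\Sigma$ and the lifts of the $\chi$-hyperbolic measures of $f$, and corresponding measures are isomorphic. For $\chi=0$, all hyperbolic measures are coded at once. In that case H\"older continuity cannot be required, even for surface diffeomorphisms (see \cite{Buz20}, and compare Question 3 there).

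Theorem \ref{theo:main} is the case of constant sequences in the next result. An \emph{orbit} of $\ff=(f_n)\in\cE^\Z$ is a sequence $y\in M^\Z$ with $f_n(y_n)=y_{n+1}$ for all $n$.

\begin{theorem}\label{theo:random}
Let $\chi\ge0$. There are a countable set $\cA$, a constant $C$ and, for each $f\in\cE$, a locally finite graph $\to_f$ on $\cA$ depending measurably on $f$, with the following property. For each $\ff\in\cE^\Z$ there is a map $\pi_\ff$ from
\[
\Sigma(\ff)=\{a\in\cA^\Z:\ a_n\to_{f_n}a_{n+1}\text{ for all }n\}
\]
to the set of orbits of $\ff$, such that $\pi_{\sigma\ff}\circ\sigma=\sigma\circ\pi_\ff$ and

i) if $a_n=b_n$ for $|n|\le N$, then $\dist(\pi_\ff(a)_0,\pi_\ff(b)_0)\le C\min\{e^{-\chi N},(N+1)^{-1}\}$;

ii) $\pi_\ff$ is injective on $\Sigma(\ff)^\#$;

iii) let $\PP$ be an ergodic shift-invariant probability measure on the set of pairs $(\ff,y)$ with $y$ an orbit of $\ff$, and suppose that $\log^+\norm{f_0}_{C^{1+\beta}}$ is integrable. Then $y\in\pi_\ff(\Sigma(\ff)^\#)$ almost surely if and only if the cocycle $Df_0(y_0)$ has no Lyapunov exponent in $[-\chi,\chi]$.
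\end{theorem}

For instance, independent identically distributed maps are coded by independent identically distributed transition matrices.

Theorem \ref{theo:main} makes the theory of countable Markov shifts available for every smooth map. We recall two facts from that theory. Let $\Sigma'$ be an irreducible Markov shift of period $q$, and suppose that the supremum $h'$ of the entropies of its invariant probability measures is finite.
\begin{itemize}
\item[(M1)] A bounded H\"older function on $\Sigma'$ has at most one equilibrium state, and this measure is isomorphic to the product of a Bernoulli scheme and a finite rotation \cite{BS03,Sar11,Dao13}.
\item[(M2)] Let $Z_n(a)$ be the number of closed paths of length $n$ based at the vertex $a$. Then $\frac1{qn}\log Z_{qn}(a)\to h'$. If an invariant probability measure $\nu$ has entropy $h'$, then $e^{-qnh'}Z_{qn}(a)\to q\,\nu\{a_0=a\}$ (see \cite{Gur70} and \cite[Chapter 7]{Kit98}).
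\end{itemize}

\begin{corollary}\label{cor:main}
Let $f\in\cE$.

i) A H\"older function $\varphi:M\to\R$ has at most countably many hyperbolic ergodic equilibrium states. The natural extension of each of them is isomorphic to the product of a Bernoulli scheme and a finite rotation.

ii) If $f$ has a hyperbolic ergodic measure of entropy $h$, then there is $q\ge1$ with
\[
\liminf_{n\to\infty}e^{-qnh}\,\#\operatorname{Fix}(f^{qn})\ge q .
\]
\end{corollary}

\begin{proof}
A hyperbolic ergodic measure $\mu$ is $\chi$-hyperbolic for some rational $\chi>0$. The corresponding measure $\nu$ on $\Sigma$ is carried by an irreducible component $\Sigma'$. Every invariant probability measure on $\Sigma'$ is isomorphic to its image under $\pi$, so $h'\le h_{\rm top}(f)<\infty$. For the same reason, if $\mu$ is an equilibrium state of $\varphi$, then $\nu$ is an equilibrium state of $a\mapsto\varphi(\pi(a)_0)$ on $\Sigma'$. There are countably many pairs $(\chi,\Sigma')$, so i) follows from (M1).

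For ii), note that $\pi$ is injective on periodic sequences. If $h'>h$, use the first limit in (M2). If $h'=h$, sum the second limit over $a$ and use Fatou's lemma.
\end{proof}

For example, let $f$ be a $C^\infty$ map of a closed surface with $|\det Df|\le1$ and positive topological entropy. It has an ergodic measure of maximal entropy \cite{New89}, and every such measure is hyperbolic by Ruelle's inequality \cite{Rue78}. Hence there are at most countably many of them, and ii) holds with $h=h_{\rm top}(f)$.

Measures that are not adapted occur in very simple systems, even among measures of maximal entropy.

\begin{example}
Let $\psi:\R/\Z\to\R$ be a $C^\infty$ function whose zero set is a Cantor set of positive length. On $\R^2/\Z^2$ consider
\[
f(x_1,x_2)=\bigl(2x_1,\ \cos2\pi x_1+\psi(x_1)\sin2\pi x_2\bigr).
\]
The derivative is triangular, with diagonal entries $2$ and $2\pi\psi(x_1)\cos2\pi x_2$. Every ergodic measure whose first marginal is Lebesgue measure gives positive mass to the critical set and has exponents $\log2$ and $-\infty$. It is therefore not adapted, but it is coded by Theorem \ref{theo:main} for every $\chi<\log2$, however large $\psi$ may be. When $2\pi\sup|\psi|<1$ the fibers are contracted, and such a measure has maximal entropy.
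\end{example}

\section{Lyapunov norms}\label{sec:norms}

We work in $\R^d$, and return to $M$ in Section \ref{subsec:conclusion}. Euclidean norms of vectors and operators are denoted by $|\cdot|$. Fix $\chi\ge0$ and put
\[
c=22/\beta,\qquad\varepsilon=1/(100c),\qquad R_*=10^4e^{\chi}.
\]
All numbers called $R$ below are at least $R_*$. We use this freely to absorb numerical constants into powers of $R$.

A \emph{gauged map} is a $C^1$ map $F:\{\rho>0\}\to\R^d$, together with a $1$-Lipschitz function $\rho:\R^d\to[0,1/R_*]$ vanishing outside the unit ball, such that
\begin{equation}\label{eq:gauge}
|DF(p)|\le\frac1{\rho(p)},\qquad|DF(q)-DF(p)|\le\frac{|q-p|^\beta}{\rho(p)}\qquad\text{whenever }|q-p|<\rho(p).
\end{equation}
No lower bound on $DF$ is assumed. Throughout, $(F_n,\rho_n)_{n\in\Z}$ is a sequence of gauged maps. An \emph{orbit} is a sequence $y$ with $\rho_n(y_n)>0$ and $F_n(y_n)=y_{n+1}$.

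\subsection{The Lyapunov norm along an orbit}

Let $y$ be an orbit and $B_n=DF_n(y_n)$. A \emph{solution} is a sequence of vectors, indexed by an interval of integers, with $v_{m+1}=B_mv_m$. Let $E^s_n$ be the space of values $v_n$ of the solutions $(v_m)_{m\ge n}$ that tend to zero. Let $E^u_n$ be the space of values $v_n$ of the solutions $(v_m)_{m\le n}$ that tend to zero. Clearly $B_nE^s_n\subset E^s_{n+1}$ and $B_nE^u_n=E^u_{n+1}$.

Suppose that, for all $n$, we have $\R^d=E^s_n\oplus E^u_n$ and $B_n$ is injective on $E^u_n$. Let $P_n$ and $Q_n$ be the associated projections onto $E^s_n$ and $E^u_n$. For $m\ge n$ write $B_{m,n}=B_{m-1}\cdots B_n$. For $m<n$ let $B_{m,n}:E^u_n\to E^u_m$ be the inverse of $B_{n,m}|_{E^u_m}$. Put
\begin{equation}\label{eq:SU}
S_n(v)=\sum_{m\ge n}e^{\chi(m-n)}|B_{m,n}P_nv|,\qquad U_n(v)=\sum_{m\le n}e^{\chi(n-m)}|B_{m,n}Q_nv| .
\end{equation}
The \emph{Lyapunov norm} is $\norm v_n=\max\{S_n(v),U_n(v)\}$. Next, let
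\[
K_n=\max_{|v|=1}\norm v_n,\quad W_n=K_n+\frac1{\rho_n(y_n)},\quad\kappa_n=\frac1{K_n+K_{n+1}},\quad\lambda_n=e^{-\varepsilon\kappa_n},
\]
and $\tau(m,n)=\tau(n,m)=\kappa_m+\dots+\kappa_{n-1}$ for $m\le n$. Finally, put
\begin{equation}\label{eq:R}
R_n^+=\sum_{m\ge n}W_me^{-\varepsilon\tau(m,n)},\qquad R_n^-=\sum_{m<n}W_me^{-\varepsilon\tau(m,n)},\qquad R_n=R_n^++R_n^- .
\end{equation}
We call $y$ \emph{admissible} if it has a splitting as above and all the series \eqref{eq:SU} and \eqref{eq:R} converge. In that case
\begin{equation}\label{eq:identities}
\begin{aligned}
S_n(v)&=|P_nv|+e^\chi S_{n+1}(B_nv),& R_n^+&=W_n+\lambda_nR^+_{n+1},\\
U_{n+1}(B_nv)&=|Q_{n+1}B_nv|+e^\chi U_n(v),\quad& R^-_{n+1}&=\lambda_n(W_n+R_n^-).
\end{aligned}
\end{equation}

By a \emph{stationary orbit} we mean a sequence $(F_n,\rho_n,y_n)$ as above that depends measurably on a point of a standard probability space, on which an invertible ergodic transformation $T$ acts by shifting the index $n$, and for which $\log\rho_0(y_0)$ is integrable. By \eqref{eq:gauge}, the cocycle $B_0$ then has Lyapunov exponents. We shall use the following well-known fact several times.

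\begin{lemma}\label{lem:tempered}
Let $h$ be a finite measurable function. If the positive or the negative part of $h\circ T-h$ is integrable, then $h\circ T^n/n\to0$ almost everywhere as $n\to\pm\infty$.
\end{lemma}

\begin{proof}
Both limits exist in $[-\infty,\infty]$ by Birkhoff's theorem, and they vanish by Poincar\'e recurrence.
\end{proof}

\begin{proposition}\label{prop:typical}
If a stationary orbit has no Lyapunov exponent in $[-\chi,\chi]$, then almost surely it is admissible and $\liminf_{n\to\pm\infty}R_n<\infty$.
\end{proposition}

\begin{proof}
For the moment, let $E^s_n$ and $E^u_n$ denote the sums of the Oseledets spaces with exponents below $-\chi$ and above $\chi$, and use them in the definitions above. Let $B^u_n=B_n|_{E^u_n}$. The function $\log|\det B_0^u|$ has integrable positive part, and its Birkhoff averages converge to the sum of the positive exponents. So it is integrable. By Cramer's rule, $\log^+|(B^u_0)^{-1}|$ is integrable too. Hence the two-sided Oseledets theorem applies to $B^u$, and both series \eqref{eq:SU} converge.

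Let $K^s_n$ and $K^u_n$ be the least numbers $\ge1$ with $S_n\le K^s_n|\cdot|$ on $E^s_n$ and $U_n\le K^u_n|\cdot|$ on $E^u_n$. Then
\[
K^s_0\le1+e^\chi|B_0|K^s_1,\qquad K^u_1\le1+e^\chi|(B^u_0)^{-1}|K^u_0,\qquad Q_0=(B^u_0)^{-1}Q_1B_0 .
\]
Thus Lemma \ref{lem:tempered} applies to $\log K^s_0$, $\log K^u_0$ and $\log^+|Q_0|$. Since $K_n\le(1+|Q_n|)\max\{K^s_n,K^u_n\}$ and $\log\rho_0(y_0)$ is integrable, we get $\log W_n=o(|n|)$. On the other hand, $\tau(0,n)/|n|$ tends to the mean of $\kappa_0$, which is positive. So the series \eqref{eq:R} converge, and Poincar\'e recurrence gives $\liminf_{n\to\pm\infty}R_n<\infty$.

It remains to see that the two definitions of $E^s_n$ and $E^u_n$ agree. Vectors in $E^s_n$ tend to zero in the future, and all others grow. Vectors in $E^u_n$ have a past that tends to zero. Conversely, if a solution $(v_m)_{m\le n}$ tends to zero, then $S_n(v_n)\le S_m(v_m)\le R_m|v_m|$, and the right side tends to zero along a subsequence. Hence $v_n\in E^u_n$.
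\end{proof}

\subsection{Approximate Lyapunov norms}

We now detach these quantities from orbits. A \emph{frame} is a tuple $\xi=(p,P,S,U,R^+,R^-)$, where $|p|\le1$, $P$ is a linear projection of $\R^d$, $R^\pm\ge0$, and $S,U$ are seminorms such that, with $Q=I-P$,
\[
|Pv|\le S(v)=S(Pv),\qquad|Qv|\le U(v)=U(Qv).
\]
We write $\norm v=\max\{S(v),U(v)\}$, $K=\max_{|v|=1}\norm v$ and $R=R^++R^-$, and we require $R\ge\max\{K,R_*\}$. Observe that $K\ge\max\{1,|P|,|Q|\}$ and $\frac12|v|\le\norm v\le K|v|$. The \emph{cones} of $\xi$ are
\[
\cC^s=\{v:S(v)\ge U(v)\},\qquad\cC^u=\{v:U(v)\ge S(v)\}.
\]
Objects attached to frames $\xi'$ or $\xi_n$ carry the same prime or index.

Given a gauged map $(F,\rho)$ and two frames, we write $\xi\to_F\xi'$ if $\rho(p)>0$, the projections $P$ and $P'$ have the same rank, and the following inequalities hold for all unit vectors $v$. Here $A=DF(p)$, $W=K+1/\rho(p)$, $\kappa=1/(K+K')$, $\lambda=e^{-\varepsilon\kappa}$ and $\eta=R^{-3c}$.
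\begin{gather}
|F(p)-p'|\le\eta,\qquad|Q'AP|\le\eta,\tag{E1}\label{E1}\\
\bigl|S(v)-|Pv|-e^\chi S'(Av)\bigr|\le\eta,\qquad\bigl|U'(Av)-|Q'Av|-e^\chi U(v)\bigr|\le\eta,\tag{E2}\label{E2}\\
|R^+-W-\lambda R'^+|\le\eta,\qquad|R'^--\lambda(W+R^-)|\le\eta.\tag{E3}\label{E3}
\end{gather}
A \emph{chain} is a sequence of frames $(\xi_n)_{n\in\Z}$ with $\xi_n\to_{F_n}\xi_{n+1}$ for all $n$. We define $A_n$, $W_n$, $\kappa_n$, $\lambda_n$, $\eta_n$ and $\tau(m,n)$ accordingly. A chain is \emph{recurrent} if $\liminf_{n\to\pm\infty}R_n<\infty$. By \eqref{eq:identities}, the \emph{Lyapunov frames} $(y_n,P_n,S_n,U_n,R^+_n,R^-_n)$ of an admissible orbit form a chain for which the left sides of \eqref{E1}--\eqref{E3} vanish.

\begin{lemma}\label{lem:slow}
If $\xi\to_F\xi'$, then
\begin{equation}\label{eq:slow}
\frac1{\rho(p)}\le R,\qquad\frac1{3R}\le\kappa\le\frac12,\qquad(R'/R)^s\le e^{\kappa/10}\quad\text{for }|s|\le4c,
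\end{equation}
and
\begin{equation}\label{eq:holder}
|DF(q)-A|\le R^{-21}\quad\text{whenever }|q-p|\le R^{-c}.
\end{equation}
Along any chain,
\begin{equation}\label{eq:sum}
\sum_{m\in\Z}R_m^{-s}e^{-\tau(m,n)/2}\le30R_n^{1-s}\qquad\text{for }1\le s\le4c .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E3}, $W\le R+1$, so $1/\rho(p)\le R$. Together with \eqref{eq:gauge} and $c\beta=22$, this gives \eqref{eq:holder}. Eliminating $W$ from \eqref{E3}, we get $|R-\lambda R'^+-\lambda^{-1}R'^-|\le3\eta$. Therefore $|\log(R'/R)|\le\varepsilon\kappa+\eta$. In particular $K'\le R'\le2R$, so $\kappa\ge1/(3R)$ and $\eta\le\varepsilon\kappa$. Since $8c\varepsilon\le1/10$, \eqref{eq:slow} follows.

For \eqref{eq:sum}, we use $R_m^{1-s}\le R_n^{1-s}e^{\tau(m,n)/4}$ and $R_m^{-1}\le3\kappa_m\le15(1-e^{-\kappa_m/4})$. The $m$th term is thus at most $15R_n^{1-s}|e^{-\tau(m,n)/4}-e^{-\tau(m+1,n)/4}|$, and these differences telescope on each side of $n$.
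\end{proof}

\begin{lemma}\label{lem:cones}
Let $\xi\to_F\xi'$ and $\theta=e^{-\chi-\kappa/2}$. Suppose that $|v'-Av|\le R^{-20}|v|$. Then
\begin{align}
\bigl|S(v)-|Pv|-e^\chi S'(v')\bigr|&\le R^{-18}\norm v,\label{eq:Sapprox}\\
\bigl|U'(v')-|Q'v'|-e^\chi U(v)\bigr|&\le R^{-18}\norm v.\label{eq:Uapprox}
\end{align}
Moreover,

i) $S'(v')\le\theta\norm v$;

ii) if $v\in\cC^u$, then $v'\in\cC'^u$ and $\norm v\le\theta\norm{v'}'$;

iii) if $v'\in\cC'^s$, then $v\in\cC^s$ and $\norm{v'}'\le\theta\norm v$.
\end{lemma}

\begin{proof}
By \eqref{E2}, both left sides are at most $(\eta+2e^\chi K'R^{-20})|v|$. As $e^\chi\le10^{-4}R$, $K'\le2R$ and $|v|\le2\norm v$, we obtain \eqref{eq:Sapprox} and \eqref{eq:Uapprox}. Now $|Pv|\ge\kappa S(v)$, $|Q'v'|\ge\kappa U'(v')$ and $R^{-18}\le\kappa/10$. Hence
\[
e^\chi S'(v')\le(1-\kappa)S(v)+\tfrac{\kappa}{10}\norm v,\qquad e^\chi U(v)\le(1-\kappa)U'(v')+\tfrac\kappa{10}\norm v .
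\]
The first inequality gives i). If $v\in\cC^u$, the second gives $\norm v\le\theta U'(v')$, and then $S'(v')\le U'(v')$ by i). This is ii). If $v'\in\cC'^s$, then $\norm{v'}'\le\theta\norm v$ by i). Since $\theta<1$, part ii) shows that $v$ is not a non-zero vector of $\cC^u$. So $v\in\cC^s$.
\end{proof}

Along a chain, we call $(v_m)$ an \emph{almost solution} if $|v_{m+1}-A_mv_m|\le R_m^{-20}|v_m|$ wherever this makes sense. Put $\theta(m,n)=e^{-\chi|m-n|-\tau(m,n)/2}$. By Lemma \ref{lem:cones}, almost solutions satisfy, for $m\le n$,
\begin{equation}\label{eq:cones}
\begin{aligned}
v_m\in\cC^u_m\ &\Longrightarrow\ v_n\in\cC^u_n\ \text{ and }\ \norm{v_m}_m\le\theta(m,n)\norm{v_n}_n,\\
v_n\in\cC^s_n\ &\Longrightarrow\ v_m\in\cC^s_m\ \text{ and }\ \norm{v_n}_n\le\theta(m,n)\norm{v_m}_m .
\end{aligned}
\end{equation}

\section{Proof of the main results}

\subsection{Shadowing of chains}

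The analytic part of the proof is contained in the next proposition. Whenever a chain and an orbit appear together, we put a bar over the quantities that belong to the Lyapunov frames of the orbit.

\begin{proposition}\label{prop:shadow}
For every chain there is a unique orbit $y$ with $|y_n-p_n|\le R_n^{-c}$ for all $n$. It satisfies $|y_n-p_n|\le2R_n^{-2c}$. If the chain is recurrent, then $y$ is admissible and
\begin{equation}\label{eq:compare}
\tfrac12\bar R_n\le R_n\le\tfrac32\bar R_n\qquad\text{for all }n .
\end{equation}
\end{proposition}

We say that $y$ \emph{shadows} the chain. The proposition is the combination of three lemmas, in which a chain is fixed.

\begin{lemma}[Uniqueness]\label{lem:unique}
If two orbits $y$ and $z$ stay within $R_n^{-c}$ of $p_n$ for $|n|\le N$, then $|y_0-z_0|\le60\min\{e^{-\chi N},(N+1)^{-1}\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, $v_n=y_n-z_n$ is an almost solution on $[-N,N]$, and $\norm{v_n}_n\le R_n^{-1}$. If $v_0\in\cC^u_0$, then \eqref{eq:cones} gives $\norm{v_0}_0\le\theta(0,n)R_n^{-1}$ for $0\le n\le N$. If $v_0\in\cC^s_0$, the same holds for $-N\le n\le0$. Taking $|n|=N$ gives the first bound. Summing over $n$ and using \eqref{eq:sum} with $s=1$ gives the second.
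\end{proof}

\begin{lemma}[Existence]\label{lem:exist}
There is an orbit $y$ with $|y_n-p_n|\le2R_n^{-2c}$ for all $n$.
\end{lemma}

\begin{proof}
Let $r_n=R_n^{-2c}$ and $\mathcal B=\prod_n\{v:\norm v_n\le r_n\}$. This is a compact convex subset of $(\R^d)^\Z$ in the product topology. For $\norm v_n\le r_n$ write
\[
G_n(v)=F_n(p_n+v)-p_{n+1}=A_nv+h_n(v).
\]
By \eqref{E1} and \eqref{eq:holder}, $|h_n(v)|\le3R_n^{-21}r_n$. Let $L_n:\im Q_n\to\im Q_{n+1}$ be the restriction of $Q_{n+1}A_n$. By Lemma \ref{lem:cones} ii), $U_n(u)\le e^{-\kappa_n/2}U_{n+1}(L_nu)$ for $u\in\im Q_n$. As the ranks agree, $L_n$ is invertible. Define a continuous map on $\mathcal B$ by
\[
\Phi(v)_n=P_nG_{n-1}(v_{n-1})+L_n^{-1}Q_{n+1}\bigl(v_{n+1}-A_nP_nv_n-h_n(v_n)\bigr).
\]
By \eqref{E1}, $K_{n+1}\bigl(|h_n(v_n)|+|Q_{n+1}A_nP_nv_n|\bigr)\le\kappa_nr_n/10$. Therefore, by Lemma \ref{lem:cones} i) and \eqref{eq:slow},
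\begin{align*}
S_{n+1}(\Phi(v)_{n+1})&\le\bigl(e^{-\kappa_n/2}+\tfrac{\kappa_n}{10}\bigr)r_n\le e^{-\kappa_n/10}r_n\le r_{n+1},\\
U_n(\Phi(v)_n)&\le e^{-\kappa_n/2}\bigl(r_{n+1}+\tfrac{\kappa_n}{10}r_n\bigr)\le r_n .
\end{align*}
So $\Phi(\mathcal B)\subset\mathcal B$, and the Schauder--Tychonoff theorem gives a fixed point $v$. Applying $P_{n+1}$ to $v_{n+1}=\Phi(v)_{n+1}$ and $L_nQ_n$ to $v_n=\Phi(v)_n$, we see that both projections of $v_{n+1}-G_n(v_n)$ vanish. Hence $y_n=p_n+v_n$ is the required orbit.
\end{proof}

\begin{lemma}[Comparison]\label{lem:compare}
If the chain is recurrent, then this orbit is admissible and \eqref{eq:compare} holds.
\end{lemma}

\begin{proof}
By \eqref{eq:holder}, solutions along $y$ are almost solutions along the chain. By recurrence and \eqref{eq:slow}, $\tau(m,n)\to\infty$ as $|m|\to\infty$.

\smallskip
\emph{Step 1: the splitting.} A solution $(v_m)_{m\ge n}$ tends to zero if and only if $v_m\in\cC^s_m$ for all $m$. Indeed, the ``if'' part follows from \eqref{eq:cones}. If some $v_m$ is outside $\cC^s_m$, then $\norm{v_j}_j\ge\norm{v_m}_m>0$ for $j\ge m$, and $|v_j|$ is bounded below along any subsequence on which $R_j$ is bounded. In the same way, a solution $(v_m)_{m\le n}$ tends to zero if and only if $v_m\in\cC^u_m$ for all $m$. For $v\in E^s_n\cap E^u_n$ we get $\norm v_n\le\theta(n,n+1)^2\norm v_n$, so $v=0$.

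Let $k$ be the rank of the $Q_n$. For $m>n$, the kernel of $Q_mB_{m,n}$ contains a subspace of dimension $d-k$. By \eqref{eq:cones}, solutions starting in it lie in $\cC^s_j$ for $n\le j\le m$. Any limit of these subspaces as $m\to+\infty$ is therefore contained in $E^s_n$. For $m<n$, the space $B_{n,m}(\im Q_m)$ has dimension $k$ by \eqref{eq:cones}. Each of its vectors $v$ is the last term of a solution with $v_j\in\cC^u_j$ and $|v_j|\le2\norm v_n$ for $m\le j\le n$. By a diagonal argument, any limit of these spaces as $m\to-\infty$ is contained in $E^u_n$.

It follows that $\R^d=E^s_n\oplus E^u_n$ and $\dim E^u_n=k$ for all $n$. In particular, the surjection $B_n:E^u_n\to E^u_{n+1}$ is injective.

\smallskip
\emph{Step 2: these spaces are close to $\im P_n$ and $\im Q_n$.} For $v\in E^s_n$ or $v\in E^u_n$, let $(v_m)$ be the corresponding solution with $v_n=v$ that tends to zero. In both cases $\norm{v_m}_m\le\theta(m,n)\norm v_n$. By \eqref{eq:Uapprox} and \eqref{eq:Sapprox},
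\begin{align*}
U_m(v_m)&\le U_{m+1}(v_{m+1})+R_m^{-18}\norm{v_m}_m,\\
S_{m+1}(v_{m+1})&\le S_m(v_m)+R_m^{-18}\norm{v_m}_m .
\end{align*}
Sum the first inequality over $m\ge n$ if $v\in E^s_n$, and the second over $m<n$ if $v\in E^u_n$. By \eqref{eq:sum},
\begin{equation}\label{eq:narrow}
U_n\le R_n^{-16}\norm\cdot_n\ \text{ on }E^s_n,\qquad S_n\le R_n^{-16}\norm\cdot_n\ \text{ on }E^u_n .
\end{equation}

\smallskip
\emph{Step 3: the norms.} Let $v\in E^s_n$. Then $S_m(v_m)=\norm{v_m}_m$, and $|P_mv_m|$ differs from $|v_m|$ by at most $U_m(v_m)$. So \eqref{eq:Sapprox} and \eqref{eq:narrow} give
\[
\bigl|\,\norm{v_m}_m-|v_m|-e^\chi\norm{v_{m+1}}_{m+1}\bigr|\le2R_m^{-16}\norm{v_m}_m\qquad(m\ge n).
\]
For $v\in E^u_n$, we use \eqref{eq:Uapprox} at time $m-1$, together with \eqref{eq:narrow} and \eqref{eq:slow}, and find
\[
\bigl|\,\norm{v_m}_m-|v_m|-e^\chi\norm{v_{m-1}}_{m-1}\bigr|\le2R_m^{-16}\norm{v_m}_m\qquad(m\le n).
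\]
In either case, multiply by $e^{\chi|m-n|}$ and sum over $m$. The sum telescopes, and $e^{\chi|m-n|}\norm{v_m}_m\le e^{-\tau(m,n)/2}\norm v_n\to0$. By \eqref{eq:sum},
\begin{equation}\label{eq:telescope}
\Bigl|\,\norm v_n-\sum_me^{\chi|m-n|}|v_m|\,\Bigr|\le60R_n^{-15}\norm v_n\le R_n^{-14}\norm v_n .
\end{equation}
Thus the series defining $\bar S_n$ and $\bar U_n$ converge.

Now take any $v=v^s+v^u\in E^s_n\oplus E^u_n$, and let $t=\max\{\norm{v^s}_n,\norm{v^u}_n\}$. By \eqref{eq:narrow}, $\norm v_n$ is within $R_n^{-14}t$ of $t$. By \eqref{eq:telescope}, so is $\max\{\bar S_n(v),\bar U_n(v)\}$. Consequently $|\bar K_n-K_n|\le3R_n^{-14}K_n\le R_n^{-12}$.

\smallskip
\emph{Step 4: the scales.} Since $\rho_n$ is $1$-Lipschitz and $\rho_n(p_n)\ge1/R_n$, Step 3 gives
\[
|\bar W_n-W_n|\le2R_n^{-12},\qquad|\bar\lambda_n-\lambda_n|\le|\bar\kappa_n-\kappa_n|\le R_n^{-12}.
\]
In particular $\bar\kappa_n\ge\kappa_n/2$. We may therefore rewrite \eqref{E3} as
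\[
R_n^+=\bar W_n+e_n+\bar\lambda_nR^+_{n+1},\qquad R^-_{n+1}=\bar\lambda_n(\bar W_n+e'_n+R^-_n),
\]
where $|e_n|,|e_n'|\le1\le\bar W_n/2$. Iterating, we get for $i<n<j$
\begin{align*}
R_n^+&=\sum_{n\le m<j}(\bar W_m+e_m)e^{-\varepsilon\bar\tau(m,n)}+e^{-\varepsilon\bar\tau(j,n)}R_j^+,\\
R_n^-&=\sum_{i\le m<n}(\bar W_m+e'_m)e^{-\varepsilon\bar\tau(m,n)}+e^{-\varepsilon\bar\tau(i,n)}R_i^- .
\end{align*}
Let $j\to+\infty$ and $i\to-\infty$ along subsequences on which $R_j$ and $R_i$ are bounded. The last terms tend to zero. So the series defining $\bar R_n^\pm$ converge, and $\frac12\bar R^\pm_n\le R_n^\pm\le\frac32\bar R^\pm_n$.
\end{proof}

This proves Proposition \ref{prop:shadow}.

\subsection{A countable set of frames}

Define the distance between two frames as the largest of the distances between their six components, seminorms being compared uniformly on the unit sphere. For each integer $t$, the frames with $t\le R<t+1$ form a totally bounded set, by the Arzel\`a--Ascoli theorem. Choosing a finite net in each of these sets, we obtain a set $\cV$ of frames such that
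\begin{itemize}
\item $\{\xi\in\cV:R\le t\}$ is finite for every $t$;
\item every frame $\xi$ is within $R^{-4c/\beta}$ of an element of $\cV$.
\end{itemize}
The set $\cV$ does not depend on the maps. A \emph{$\cV$-chain} is a chain with all its frames in $\cV$.

\begin{lemma}\label{lem:net}
An admissible orbit with $\liminf_{n\to\pm\infty}\bar R_n<\infty$ shadows a recurrent $\cV$-chain.
\end{lemma}

\begin{proof}
Replace each Lyapunov frame by an element of $\cV$ as above. Consider two consecutive Lyapunov frames $\xi$ and $\xi'$. By \eqref{eq:gauge} and \eqref{eq:slow}, the replacement changes each of their components, and each of $F(p)$, $A$, $W$ and $\lambda$, by at most $3R^{2-4c}$. All these quantities, and also $Q$, $Q'$ and $e^\chi$, have size at most $3R$. Ranks are unchanged, and $\rho(p)$ remains positive.

Each expression estimated in \eqref{E1}--\eqref{E3} was zero. It has at most three terms, each a product or composition of at most three of these quantities. After the replacement it is therefore at most $243R^{4-4c}\le(2R)^{-3c}$, which is less than the new value of $\eta$. So the new frames form a chain. It is clearly recurrent and shadowed by the orbit.
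\end{proof}

For $\xi,\xi'\in\cV$ write $\xi\sim\xi'$ if
\[
1/3\le R/R'\le3\qquad\text{and}\qquad|p-p'|\le2R^{-2c}+2R'^{-2c}.
\]
This relation is reflexive and symmetric, and each element of $\cV$ is related to finitely many others. Two $\cV$-chains are \emph{related} if $\xi_n\sim\xi'_n$ for all $n$.

\begin{lemma}\label{lem:bowen}
Let $(\xi_n)$ and $(\xi'_n)$ be $\cV$-chains, shadowed by $y$ and $y'$.

i) If $\xi_n\sim\xi'_n$ for $|n|\le N$, then $|y_0-y'_0|\le60\min\{e^{-\chi N},(N+1)^{-1}\}$. In particular, related chains are shadowed by the same orbit.

ii) If both chains are recurrent and $y=y'$, then they are related.
\end{lemma}

\begin{proof}
If $\xi_n\sim\xi'_n$, then $|y'_n-p_n|\le(2+4\cdot9^c)R_n^{-2c}\le R_n^{-c}$. So i) follows from Lemma \ref{lem:unique}. Part ii) is immediate from Proposition \ref{prop:shadow}.
\end{proof}

\subsection{The injective coding}

An orbit may shadow many $\cV$-chains, and we will code it by all the recurrent ones at once. To certify by a one-step rule that no chain has been left out, we also record how long each excluded frame survives in the future and in the past.

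For a finite non-empty set $V\subset\cV$, let $N(V)$ be the finite set of elements of $\cV$ related to every element of $V$. A \emph{letter} is a tuple $a=(V,t^+,t^-,\ell^+,\ell^-)$ such that
\begin{itemize}
\item $t^\pm:N(V)\to\{0,1,\dots,\infty\}$ and $V=\{\xi\in N(V):t^+(\xi)=t^-(\xi)=\infty\}$;
\item $\ell^\pm$ are integers with $\ell^\pm\ge g:=\max\{g^0,g^+,g^-\}$, where $g^0=\lceil\max_V\log R\rceil$ and $g^\pm$ is the largest finite value of $t^\pm$ (zero if there is none).
\end{itemize}
The first condition implies that the elements of $V$ are pairwise related. Let $\cA$ be the set of letters. For a gauged map $F$ we write $a\to_Fa'$ if, for all $\xi\in N(V)$ and $\xi'\in N(V')$,
\begin{gather}
\begin{aligned}
t^+(\xi)&=\max\{1+t'^+(\zeta'):\ \zeta'\in N(V'),\ \xi\to_F\zeta'\},\\
t'^-(\xi')&=\max\{1+t^-(\zeta):\ \zeta\in N(V),\ \zeta\to_F\xi'\},
\end{aligned}\label{eq:t}\\
\ell^+=\max\{g,\ell'^+-1\},\qquad\ell'^-=\max\{g',\ell^--1\},\label{eq:ell}
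\end{gather}
where the maximum of the empty set is $0$.

The rule \eqref{eq:ell}, which is modeled on the one for chart sizes in \cite{Sar13}, makes this graph locally finite. Indeed, let $\ell=\max\{\ell^+,\ell^-\}$. Along an edge, $\ell'^+\le\ell+1$ and $\ell'^-\le\max\{\ell'^+,\ell^-\}\le\ell+1$. By symmetry $|\ell-\ell'|\le1$. Moreover, only finitely many letters have $\ell$ below a given bound.

Let $\Sigma$ be the set of $a\in\cA^\Z$ with $a_n\to_{F_n}a_{n+1}$ for all $n$. For an orbit $y$, let $V_n(y)$ be the set of $n$th terms of the recurrent $\cV$-chains that $y$ shadows.

\begin{proposition}\label{prop:inject}
For each $a\in\Sigma$ there are chains in $\prod_nV_n$, and they are all shadowed by the same orbit $\pi(a)$. If $a_n=b_n$ for $|n|\le N$, then
\[
|\pi(a)_0-\pi(b)_0|\le60\min\{e^{-\chi N},(N+1)^{-1}\}.
\]
The map $\pi$ is injective on $\Sigma^\#$.
\end{proposition}

\begin{proof}
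By \eqref{eq:t} and induction on $j$, we have $t_n^+(\xi)\ge j$ if and only if there is a path $\xi=\xi_n\to_{F_n}\cdots\to_{F_{n+j-1}}\xi_{n+j}$ with each $\xi_m\in N(V_m)$. Likewise, $t_n^-(\xi)$ is the supremum of the lengths of such paths ending at $\xi$ at time $n$. In particular, the sequence $(V_n)$ determines all the $t^\pm_n$. By K\"onig's lemma,
\begin{equation}\label{eq:konig}
V_n=\Bigl\{\xi_n:\ (\xi_m)\text{ is a chain in }\prod\nolimits_mN(V_m)\Bigr\}.
\end{equation}
So every element of $V_n$ lies on a chain in $\prod_mV_m$. Any two such chains are related. The first two assertions now follow from Lemma \ref{lem:bowen} i).

Let $a\in\Sigma^\#$ and $y=\pi(a)$. The chains in $\prod_mV_m$ are recurrent, so $V_n\subset V_n(y)$. Conversely, a recurrent $\cV$-chain shadowed by $y$ is related to all of them, by Lemma \ref{lem:bowen} ii). It thus lies in $\prod_mN(V_m)$, and hence in $\prod_mV_m$ by \eqref{eq:konig}. Therefore $V_n=V_n(y)$, and $y$ determines $V_n$, $t_n^\pm$ and $g_n$.

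Finally, by \eqref{eq:ell}, for every $j>n$ the number $\ell^+_n$ is the maximum of $\ell_j^+-(j-n)$ and of $g_m-(m-n)$, $n\le m<j$. We let $j\to+\infty$ along the occurrences of a repeated letter, and argue in the same way in the past. This gives
\begin{equation}\label{eq:envelope}
\ell_n^+=\sup_{m\ge n}\bigl(g_m-|m-n|\bigr),\qquad\ell_n^-=\sup_{m\le n}\bigl(g_m-|m-n|\bigr).
\end{equation}
So $y$ determines $a$.
\end{proof}

\begin{proposition}\label{prop:image}
A stationary orbit belongs to $\pi(\Sigma^\#)$ almost surely if and only if it has no Lyapunov exponent in $[-\chi,\chi]$.
\end{proposition}

\begin{proof}
For $\xi\in\cV$, the event $\{\xi\in V_0(y)\}$ is the projection of a measurable subset of the product of the probability space with $\cV^\Z$. It is thus measurable for the completed measure, and $V_n=V_n(y)$ is a stationary process.

Suppose that there is no exponent in $[-\chi,\chi]$. By Proposition \ref{prop:typical} and Lemma \ref{lem:net}, the sets $V_n$ are almost surely non-empty. By Lemma \ref{lem:bowen} ii), the elements of each are pairwise related, so each is finite. A chain in $\prod_mN(V_m)$ is related to a recurrent chain shadowed by $y$. Hence it is itself recurrent and shadowed by $y$, which means that \eqref{eq:konig} holds.

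Define $t_n^\pm$ as the suprema of lengths described in the previous proof. Then \eqref{eq:t} holds, and $V_n$ is the set where both functions are infinite. From \eqref{eq:slow} and \eqref{eq:t} we get
\[
g^0_{n+1}\le g^0_n+1,\qquad g^-_{n+1}\le g^-_n+1,\qquad g^+_n\le g^+_{n+1}+1 .
\]
By Lemma \ref{lem:tempered}, $g_n=o(|n|)$. So \eqref{eq:envelope} defines finite integers, and they satisfy \eqref{eq:ell}. We have constructed a stationary sequence $a\in\Sigma$ with $\pi(a)=y$. By Poincar\'e recurrence, $a\in\Sigma^\#$ almost surely.

Conversely, suppose that $y\in\pi(\Sigma^\#)$ almost surely. Choose $t$ such that $\max_{V_0}R\le t$ with positive probability. Take a typical $y$ and a recurrent $\cV$-chain that it shadows. By Birkhoff's theorem, $R_n\le t$ on a set of positive integers of positive lower density. By \eqref{eq:slow}, there is $\alpha>0$ with $\tau(0,n)\ge2\alpha n$ for large $n$. Now let $(v_n)_{n\ge0}$ be a solution. If it stays in the cones $\cC^s_n$, then its exponent is at most $-\chi-\alpha$ by \eqref{eq:cones}. Otherwise $\norm{v_n}_n$ grows at least like $e^{(\chi+\alpha)n}$. As $|v_n|\ge\norm{v_n}_n/t$ infinitely often, the exponent is then at least $\chi+\alpha$.
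\end{proof}

\subsection{Conclusion of the proof}\label{subsec:conclusion}

Because singular derivatives are allowed, we can pass from $M$ to $\R^d$ by a retraction. Embed $M$ smoothly in the open unit ball of some $\R^d$. The Euclidean and Riemannian distances on $M$ are equivalent. Let $\Omega$ be an open tubular neighborhood of $M$ inside that ball, with a smooth retraction $r$ onto $M$ defined near $\overline\Omega$. For $f\in\cE$ put $F=f\circ r$ on $\Omega$. Let $H(f)$ be the sum of the supremum and the $\beta$-H\"older constant of $DF$ on $\Omega$, and let
\[
\rho(p)=\min\Bigl\{\dist(p,\R^d\setminus\Omega),\ \frac1{R_*+H(f)}\Bigr\}.
\]
Then $(F,\rho)$ is a gauged map. We define $\to_f$ to be the graph $\to_F$ on $\cA$. The function $H$ is Borel, and whether an edge is present depends in a Borel way on the values of $F$, $DF$ and $\rho$ at finitely many points. So the graph depends measurably on $f$.

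The orbits of $(F_n)$ lie in $M$, and they are exactly the orbits of $\ff=(f_n)$. For $x\in M$ we have $DF(x)=Df(x)\circ Dr(x)$, where $Dr(x)$ is a projection onto $T_xM$. Thus passing from $f$ to $F$ adds only the exponent $-\infty$. Moreover, on $M$ the function $1/\rho$ is at most a constant times $1+\norm f_{C^{1+\beta}}$. Hence every $\PP$ as in Theorem \ref{theo:random} iii) defines a stationary orbit. The construction of $\pi$ commutes with the shift, so Theorem \ref{theo:random} follows from Propositions \ref{prop:inject} and \ref{prop:image}.

To get Theorem \ref{theo:main}, take $f_n=f$ for all $n$. Only part i) needs a comment. If $a_n=b_n$ for $|n|\le2N$, then the coordinates of $\pi(a)$ and $\pi(b)$ with index $|n|\le N$ are at distance at most $C\min\{e^{-\chi N},(N+1)^{-1}\}$. The remaining coordinates contribute at most $2^{-N}\operatorname{diam}M$ to the distance in $\widehat M$. This completes the proof. \qed

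\begin{remark}
The proof also allows a closed set $\cD\subset M$ of discontinuities. Suppose that $f:M\setminus\cD\to M$ and that there are $C_0,s\ge1$ such that, for every $x\notin\cD$, the $C^{1+\beta}$ norm of $f$ on the ball of radius $C_0^{-1}\dist(x,\cD)^s$ about $x$ is at most $C_0\dist(x,\cD)^{-s}$. For small $c_0>0$, the map $f\circ r$ is gauged by the function equal to $\min\{\dist(p,\R^d\setminus\Omega),\,c_0\dist(r(p),\cD)^s\}$ on $\Omega$ and to zero elsewhere. So Theorem \ref{theo:main} holds for $f$, with iii) restricted to the measures that integrate $\log\dist(\cdot,\cD)$. Adaptedness is then required with respect to $\cD$ only, and the critical set remains arbitrary.
\end{remark}

\end{document}
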